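\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\renewcommand{\P}{\operatorname{\mathsf P}}
\newcommand{\E}{\operatorname{\mathsf E}}
\newcommand{\Var}{\operatorname{\mathsf{Var}}}
\newcommand{\ii}[1]{\,\mathbf I\{#1\}}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathcal D}
\newcommand{\eps}{\varepsilon}

\title{A necessary and sufficient condition for the strong law\\
of large numbers under pairwise independence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A necessary and sufficient condition on a sequence of distributions is given
for the strong law of large numbers to hold for all pairwise independent random
variables with these distributions. The normalizing sequence is arbitrary, and
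no moments are assumed. The condition comes from a two-sided estimate, with
absolute constants, of the worst-case tail of the maximal partial sum. As an
application, the exact moment condition is found for identically distributed
summands and the normalization $\sqrt n\,\ln^\gamma n$.
\end{abstract}

\tableofcontents

\section{Summary and discussion}

\subsection{Summary}

Call a finite or infinite sequence of random variables (r.v.'s) $X_1,X_2,\dots$
a \emph{realization} of distributions $\mu_1,\mu_2,\dots$ on $\R$ if the
$X_n$'s are pairwise independent and $X_n$ has distribution $\mu_n$ for each
$n$. Write $S_n:=X_1+\dots+X_n$. We determine the sequences $(\mu_n)$ all of
whose realizations obey the strong law of large numbers. For independent
summands the corresponding problem was solved by Prokhorov \cite{Pro} and Nagaev
\cite{Nag}. For pairwise independent summands with arbitrary distributions, only
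sufficient conditions and counterexamples seem to have been available; see
Subsubsection~\ref{known}.

The answer is expressed through one number attached to a finite sequence
$\xi=(\xi_1,\dots,\xi_N)$ of nonnegative r.v.'s. Only their individual
distributions are involved. Let $[N]:=\{1,\dots,N\}$, $x_+:=\max(x,0)$,
$\bar\xi_n:=\xi_n\ii{\xi_n\le1}$, and
\[
\psi_h(x):=x_+\min(x_+,h)\qquad(h>0).
\]
For $u\in(0,1)$ put
\begin{equation}\label{Lambda}
\Lambda(u):=\sum_{n=1}^N\min_{z\ge0}
\Big[z+\frac1u\E\psi_{\sqrt u}(\bar\xi_n-z)\Big].
\end{equation}
Next, for $I\subseteq[N]$ and $l=0,1,\dots$ put
\[
w_l(I):=\frac1u\sum_{n\in I}\E\xi_n^2\ii{\xi_n\le2^{-l}u},
\qquad \theta_n:=w_0([n]).
\]
Let $\D_l$ be the partition of $[N]$ into the nonempty level sets of the map
$n\mapsto\lceil4^l\theta_n\rceil$. These sets are intervals, and each member of
$\D_l$ is the union of at most four members of $\D_{l+1}$. Define
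\begin{equation}\label{Theta}
\Theta(u):=\max_m\sum_{l=0}^\infty\sum_{I\in\D_l}\sqrt{m(I)\,w_l(I)},
\end{equation}
where $m$ runs over the probability measures on $[N]$. The maximum exists, since
$w_l([N])\le4^{-l}N$. Call $u\in(0,1)$ \emph{admissible} if
\begin{equation}\label{adm}
\sum_{n=1}^N\P(\xi_n>1)\le u,\qquad\Lambda(u)\le1,\qquad\Theta(u)\le1.
\end{equation}
Finally, let $\Pi(\xi)$ be the infimum of the admissible $u$'s. We set
$\Pi(\xi):=1$ if there are none, and $\Pi(\xi):=0$ for the empty sequence.

\begin{theorem}\label{th:slln}
Let $\mu_1,\mu_2,\dots$ be any distributions on $\R$, and let
$0<b_1\le b_2\le\cdots$ with $b_n\to\infty$. Let $\xi_n:=|X_n'-X_n''|$, where
$X_n'$ and $X_n''$ are independent with distribution $\mu_n$. For integer $j$
and $\eps>0$ put
\[
B_j:=\{n\colon2^j\le b_n<2^{j+1}\},\qquad
\Pi_j(\eps):=\Pi\Big(\Big(\frac{\xi_n}{\eps2^j}\Big)_{n\in B_j}\Big).
\]
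\begin{enumerate}[(I)]
\item There exist real numbers $a_n$ such that
\begin{equation}\label{slln}
\frac{S_n-a_n}{b_n}\longrightarrow0\quad
\text{almost surely (a.s.) for every realization of $(\mu_n)$}
\end{equation}
if and only if
\begin{equation}\label{crit}
\sum_j\Pi_j(\eps)<\infty\quad\text{for every }\eps>0.
\end{equation}
\item Assume \eqref{crit}, and let $\tilde S_n$ be the partial sums of the
independent realization. Then \eqref{slln} holds for exactly those $(a_n)$ for
which $(\tilde S_n-a_n)/b_n\to0$ in probability. In particular, one may take for
$a_n$ a median of $\tilde S_n$.
\end{enumerate}
\end{theorem}

This rests on the following finite-sample result.

\begin{theorem}\label{th:max}
Let $\mu_1,\dots,\mu_N$ be symmetric, let $\xi_n$ be the absolute value of a
r.v.\ with distribution $\mu_n$, and put
\[
T(t):=\sup\P\Big(\max_{k\le N}|S_k|>t\Big),
\]
the supremum being over all realizations of $\mu_1,\dots,\mu_N$. There is an
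absolute constant $c>0$ such that for all $u\in(0,1)$:
\begin{enumerate}[(I)]
\item if $u$ is admissible, then $T(16)\le12u$;
\item if $u$ is not admissible, then $T(c)\ge cu$.
\end{enumerate}
Consequently, $T(16)\le12\,\Pi(\xi)$ and $T(c)\ge c\,\Pi(\xi)$.
\end{theorem}

Other levels $t$ are reached by rescaling. No attempt has been made to optimize
the constants. Throughout, $c$ is the constant of Theorem~\ref{th:max}, and
$A\asymp B$ means that $A/B$ lies between two positive constants.

\subsection{Discussion}

Three matters are taken up below:
\begin{enumerate}
\item the meaning of conditions \eqref{adm} and the calculation of $\Pi$;
\item an application to identically distributed summands;
\item further corollaries, and the earlier work on the problem and on the
methods.
\end{enumerate}

\subsubsection{The meaning of admissibility and the calculation of $\Pi$}

Each condition in \eqref{adm} excludes one way for a partial sum to become large
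on an event of probability about $u$. The first excludes a single large summand.
The second excludes pushing all the summands in the same direction. The third
excludes pushing them up before a random time and down after it, on many time
scales at once.

The maximum in \eqref{Theta} can be computed recursively. By the
Cauchy--Schwarz inequality,
$\Theta(u)^2=\sum_{I\in\D_0}\Theta_0(I)^2$, where
\[
\Theta_l(I)=\sqrt{w_l(I)}
+\Big(\sum_{J\in\D_{l+1},\,J\subseteq I}\Theta_{l+1}(J)^2\Big)^{1/2}
\]
and $\Theta_l\to0$ as $l\to\infty$. The same inequality gives
\begin{equation}\label{crude}
\sqrt{\theta_N}\le\Theta(u)\le\sum_{l\ge0}\sqrt{w_l([N])}.
\end{equation}
For identically distributed $\xi_n$'s the second inequality is an equality, with
$m$ uniform.

\begin{proposition}\label{prop}
Let $V_p:=\sum_n\E\xi_n^p$.
\begin{enumerate}[(i)]
\item $\Pi(\xi)\le CV_2\ln^2(2+V_1)$, where $C$ is an absolute constant.
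\item $\Pi(\xi)\le(1-2^{p/2-1})^{-2}\,V_p$ for $p\in(0,2)$.
\item Suppose that each $\xi_n$ equals $a$ with probability $\lambda/N$ and $0$
otherwise, where $2/N\le a\le1$ and $0<\lambda\le N$. Then, with absolute
constants,
\[
\Pi(\xi)\asymp\min\big\{1,\ a^2\lambda\min(1,\lambda)\ln^2(2+a\lambda)\big\}.
\]
\end{enumerate}
\end{proposition}

Part (iii) shows three regimes. Chebyshev's bound $a^2\lambda$ has the right
order when $1\le\lambda\le1/a$. For sparser summands it is too large, and for
denser ones it is too small to control the maximum.

\subsubsection{Application: identically distributed summands}

Let all $\mu_n$ be the distribution of one r.v.\ $X$, and let $1\le p<2$. Then
$S_n/n^{1/p}\to0$ a.s.\ for every realization if and only if $\E X=0$ and
$\E|X|^p<\infty$, just as for independent summands. This is due to Etemadi
\cite{Et} for $p=1$ and to Rio \cite{Rio} for $1<p<2$. Th\`anh \cite{Th}
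treated regularly varying normalizations in the same range of $p$. At $p=2$ the
analogy with independent summands breaks down.

\begin{corollary}\label{cor:iid}
Let all $\mu_n$ be the distribution of a nondegenerate r.v.\ $X$, and let
$\gamma\ge0$. Then $S_n/(\sqrt n\,\ln^\gamma n)\to0$ a.s.\ for every realization
if and only if
\begin{equation}\label{mom}
\gamma>\tfrac32,\qquad\E X=0,\qquad
\E\frac{X^2}{\ln^{2\gamma-3}(|X|+2)}<\infty.
\end{equation}
\end{corollary}

When $\E X^2<\infty$, the sufficiency follows from the Rademacher--Menshov
theorem. For independent zero-mean summands with finite variance any $\gamma>0$
suffices, by the law of the iterated logarithm.

\subsubsection{Further corollaries and earlier work}\label{known}

\begin{corollary}\label{cor:suff}
Let $X_1,X_2,\dots$ be pairwise independent with zero means. Then
$S_n/b_n\to0$ a.s.\ under either of the following conditions:
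\begin{enumerate}[(i)]
\item $\displaystyle\sum_j\Big(4^{-j}\sum_{n\in B_j}\E X_n^2\Big)
\ln^2\Big(2+2^{-j}\sum_{n\in B_j}\E|X_n|\Big)<\infty$;
\item $\sum_n\E|X_n|^p/b_n^p<\infty$ for some $p\in[1,2)$.
\end{enumerate}
\end{corollary}

The closest earlier work on Theorem~\ref{th:slln} is that of Cs\"org\H o,
Tandori and Totik \cite{CTT}. They showed that Kolmogorov's condition
$\sum\Var X_n/n^2<\infty$ does not imply the strong law under pairwise
independence, but does so if in addition
$\sum_{k\le n}\E|X_k-\E X_k|=O(n)$. The positive statement is contained in
Corollary~\ref{cor:suff}(i). Other sufficient conditions are given in
\cite{CG,Kor,Jan,AV}.

As for Theorem~\ref{th:max}, Narayanan \cite{Nar} proved that the worst-case
expected maximum of a pairwise independent $\pm1$ walk with $N$ steps is of
order $\sqrt N\ln N$. Proposition~\ref{prop}(iii) with $\lambda=N$ gives the
corresponding tails, up to constant factors in the level and in the probability.
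Bounds for the final sum of pairwise independent indicators, exact in some
cases, are in \cite{RN}.

Several known ideas enter the proofs. The functional \eqref{Theta} is modelled
on the criteria of Paszkiewicz \cite{Pas} and Bednorz \cite{Bed} for the a.s.\
convergence of orthogonal series, though their results are not used. Chaining
with a truncation level that changes with the scale is due to Rio \cite{Rio}.
The splitting in \eqref{Lambda} resembles Montgomery-Smith's description
\cite{MS} of the tails of Rademacher sums. The use of a Hilbert-type matrix for
lower bounds goes back to Menshov \cite{Men}. Biasing signs by such a matrix and
then cancelling the correlations by mixing appears in \cite{Nar}. Our
cancellations use Krivine's rounding \cite{Kri} and a complex product of the kind
used by Salem and Zygmund \cite{SZ}.

\section{Proofs}

Proposition~\ref{prop} and the corollaries are proved in
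Subsection~\ref{pf:cor}. Theorem~\ref{th:slln} is deduced from
Theorem~\ref{th:max} in Subsection~\ref{pf:slln}. The proof of
Theorem~\ref{th:max}, in Subsection~\ref{pf:max}, does not depend on these two
subsections.

\subsection{Proofs of Proposition~\ref{prop} and
Corollaries~\ref{cor:iid} and~\ref{cor:suff}}\label{pf:cor}

\begin{proof}[Proof of Proposition~\ref{prop}]
Taking $z=0$ in \eqref{Lambda} gives
\begin{equation}\label{Lcrude}
\Lambda(u)\le u^{-1}\sum_n\E\bar\xi_n^2.
\end{equation}
So the first two conditions in \eqref{adm} hold once $u\ge V_p$ for some
$p\in(0,2]$. In (i) and (ii) we may assume that the stated bound lies in
$(0,1)$.

\textbf{(i)} Let $u=KV_2$ with $K\ge1$. Then
$w_l([N])\le\min(1/K,\,2^{-l}V_1)$, so \eqref{crude} yields
$\Theta(u)\le K^{-1/2}(\log_2(1+KV_1)+5)$. This is at most $1$ for
$K=C\ln^2(2+V_1)$ with $C$ large enough.

\textbf{(ii)} Here $w_l([N])\le2^{-l(2-p)}V_p/u$, and \eqref{crude} applies
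again.

\textbf{(iii)} Put $u_0:=a^2\lambda\min(1,\lambda)$. We have
\[
\Lambda(u)=\min_{z\ge0}\big[Nz+u^{-1}\lambda\psi_{\sqrt u}(a-z)\big],\qquad
\Theta(u)=\sqrt{a^2\lambda/u}\;\#\{l\ge0\colon2^l\le u/a\}.
\]
If $u\ge u_0$, then $\Lambda(u)\le1$. If $\Lambda(u)\le1$, then the minimizing
$z$ is at most $1/N\le a/2$, whence $u\ge u_0/16$. For $a\lambda\le1$ we have
$u_0\le a$ and, provided $u_0<1$, $\Theta(u_0)\le1$; so $\Pi(\xi)\le u_0$. For
$a\lambda>1$ the upper bound follows from (i). The lower bound has been proved
if $a\lambda\le256$. Otherwise any admissible $u$ satisfies
$u/a\ge a\lambda/16$, and $\Theta(u)\le1$ then forces
$u\ge a^2\lambda\log_2^2(a\lambda/16)$.
\end{proof}

To identify the centering we use the inequality
$\E f(\tilde S_n)\le2\sum_{k\le n}\E f(X_k)$ of Pinelis
\cite[Theorem~1.1]{Pin}. It holds for independent zero-mean r.v.'s and, in
particular, for $f(x)=x^2-(|x|-1)_+^2$. Since
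$\psi_1(|x|)\le f(x)\le2\psi_1(|x|)$, for zero-mean distributions
\begin{equation}\label{cent}
\sum_{k\le n}\E\psi_1(|X_k|/b_n)\to0\quad\Longrightarrow\quad
\tilde S_n/b_n\to0\text{ in probability}.
\end{equation}

\begin{proof}[Proof of Corollary~\ref{cor:suff}]
Condition \eqref{crit} follows from parts (i) and (ii) of
Proposition~\ref{prop}. In both cases $\sum\E|X_n|^p/b_n^p<\infty$ for some
$p\in[1,2]$. Since $\psi_1(x)\le x^p$ for $x\ge0$, Kronecker's lemma and
\eqref{cent} show that one may take $a_n=0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:iid}]
Take $b_n=\sqrt n\,\ln^\gamma(n+2)$. Then
$N_j:=\#B_j\asymp4^jj^{-2\gamma}$ for large $j$. Let
$U(x):=\E\xi_1^2\ii{\xi_1\le x}$. For the sequence $(\xi_n/t)_{n\in B_j}$, the
equality case of \eqref{crude} reads
\begin{equation}\label{Thiid}
\Theta(u)=\frac{\sqrt{N_j}}{t\sqrt u}\sum_{l\ge0}\sqrt{U(2^{-l}ut)}.
\end{equation}
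By Fubini's theorem, for any $\eps,\delta>0$ the series
$\sum_{j\ge1}j^{2-2\gamma}U(\eps2^{\delta j})$ converges if and only if
$\gamma>\frac32$ and $\E\xi_1^2\ln^{3-2\gamma}(\xi_1+2)<\infty$. By the usual
symmetrization inequalities, $\xi_1$ may be replaced by $|X|$ in this moment
condition.

Suppose that the strong law holds for every realization. Let $T_j$ be the value
$T(c)$ for the sequence $(\xi_n/2^j)_{n\in B_j}$. By \eqref{crit} with
$\eps=c/16$ and Theorem~\ref{th:max}, $\sum T_j<\infty$. By
Theorem~\ref{th:max}(II), $u_j:=2T_j/c+j^{-2}$ is admissible for this sequence
when $j$ is large. Keeping the terms with $l\le j/4$ in \eqref{Thiid}, we get
\[
u_j\ge N_j4^{-j}(j/4)^2\,U(2^{j/2})\quad\text{for large }j.
\]
Since $\sum u_j<\infty$, the first and third conditions in \eqref{mom} follow.
Hence $\E|X|<\infty$. As $b_n=o(n)$, Kolmogorov's strong law for the independent
realization gives $\E X=0$.

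Conversely, assume \eqref{mom} and fix $\eps>0$. With $t=\eps2^j$ put
\[
u_j:=Kj^{2-2\gamma}U(t)+N_j\P(\xi_1>t).
\]
Then $\sum u_j<\infty$. Since $U(x)\le x^2$ and $U(\infty)>0$, the sum in
\eqref{Thiid} is at most $2j\sqrt{U(t)}$ for large $j$. By \eqref{Lcrude} and
\eqref{Thiid}, $u_j$ is therefore admissible for large $j$, if
$K=K(\eps,\gamma)$ is large enough. This proves \eqref{crit}. Finally,
\eqref{mom} gives
$n\E\psi_1(|X|/b_n)=O(nb_n^{-2}\ln^{2\gamma-3}b_n)\to0$, and \eqref{cent}
applies.
\end{proof}

\subsection{Proof of Theorem~\ref{th:slln}}\label{pf:slln}

Let $\mu_n^s$ be the distribution of $X_n'-X_n''$. For a realization $(Y_n)$ of
$(\mu_n^s)$ put
\[
M_j:=\max_{k\in B_j}\Big|\sum_{n\in B_j,\,n\le k}Y_n\Big|,
\]
with $M_j:=0$ if $B_j$ is empty. Taking differences in one direction and summing
a geometric progression in the other, one sees that
\begin{equation}\label{blocks}
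Y_1+\dots+Y_n=o(b_n)\iff M_j=o(2^j).
\end{equation}

\emph{Sufficiency and part (II).} Assume \eqref{crit}. By Theorem~\ref{th:max},
$\P(M_j>16\eps2^j)\le12\Pi_j(\eps)$. By the Borel--Cantelli lemma,
\eqref{blocks} holds a.s.\ for every realization of $(\mu_n^s)$.

Take any realization $(X_n)$ of $(\mu_n)$ and, independently of it, the
independent realization $(\tilde X_n)$. Then $(X_n-\tilde X_n)$ is a realization
of $(\mu_n^s)$, so that
\begin{equation}\label{diff}
(S_n-\tilde S_n)/b_n\to0\quad\text{a.s.}
\end{equation}
Apply this first with $(X_n)$ independent as well. Fubini's theorem then provides
constants $a_n$ with $(\tilde S_n-a_n)/b_n\to0$ a.s. Now \eqref{diff} gives
\eqref{slln} for these constants. Another sequence is suitable exactly when it
differs from $(a_n)$ by $o(b_n)$, which proves (II).

\emph{Necessity.} Suppose that $\sum_j\Pi_j(\eps)=\infty$ for some $\eps$. By
Theorem~\ref{th:max}, on each block $B_j$ there is a realization of $(\mu_n^s)$
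with $\P(M_j>c\eps2^j)\ge c\,\Pi_j(\eps)/2$. Take these realizations independent
of one another. By the second Borel--Cantelli lemma, \eqref{blocks} fails a.s.\
for the resulting sequence $(Y_n)$.

Given $(Y_n)$, draw pairs $(X_n',X_n'')$, independently for different $n$, from
the conditional distribution of $\mu_n\otimes\mu_n$ given that the difference of
the coordinates is $Y_n$. These pairs are pairwise independent. So $(X_n')$ and
$(X_n'')$ are both realizations of $(\mu_n)$, and $X_n'-X_n''=Y_n$. Hence
\eqref{slln} cannot hold for any $(a_n)$. \qed

\subsection{Proof of Theorem~\ref{th:max}}\label{pf:max}

Fix $u\in(0,1)$. Write $\Theta:=\Theta(u)$ and $s:=u^{-1/2}$. For a realization
$(X_n)$ put $Y_n:=X_n\ii{|X_n|\le u}$. We shall use the bound
\begin{equation}\label{wsmall}
w_l(I)\le2\cdot4^{-l}\qquad(I\in\D_l).
\end{equation}
It holds because the first element of $I$ contributes at most $4^{-l}u$, and the
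others together at most $4^{-l}$. The theorem will be derived from three lemmas,
which are proved afterwards.

\begin{lemma}\label{lem:chain}
If $\theta_N\le1$, then for every realization there is a r.v.\ $Z\ge0$ such that
$\E Z^2\le9u\Theta^2$ and $\max_k|Y_1+\dots+Y_k|\le8+Z$ a.s.
\end{lemma}

\begin{lemma}\label{lem:push}
Let $\kappa\in(0,1]$. Suppose that Borel functions $\rho_n$ on $[0,\infty)$
satisfy
\[
0\le\rho_n(x)\le\min(x/u,s)\ii{x\le1},\qquad\E\rho_n(\xi_n)\le1,\qquad
\sum_n\E\xi_n\rho_n(\xi_n)\ge\kappa.
\]
Then $T(\kappa/3)\ge\kappa u/2320$.
\end{lemma}

\begin{lemma}\label{lem:multi}
There is an absolute constant $\kappa_0\in(0,1)$ with the following property. If
$\theta_N\le\kappa_0$ and $\Theta>1$, then there exist a realization, an event
$F$ with $\P(F)\ge u/12$, and a random index $\tau$ such that
$\E(Y_1+\dots+Y_\tau\mid F)\ge\Theta/1700$.
\end{lemma}

\textbf{(I)} Let $u$ be admissible, and take any realization. By \eqref{crude},
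$\theta_N\le1$, and so Lemma~\ref{lem:chain} gives
\begin{equation}\label{central}
\P\big(\max\nolimits_k|Y_1+\dots+Y_k|>9\big)\le9u.
\end{equation}
Let $z_n$ be the minimizers in \eqref{Lambda}. Put
\begin{gather*}
\zeta_n:=\big(|X_n|\ii{|X_n|\le1}-z_n\big)_+,\\
W':=\sum_n\zeta_n\ii{u/2<\zeta_n\le\sqrt u},\qquad
W'':=\sum_n\zeta_n\ii{\zeta_n>\sqrt u}.
\end{gather*}
If $u<|X_n|\le1$ and $\zeta_n\le u/2$, then $|X_n|\le2z_n$. Since
$\sum z_n\le1$, it follows that
\begin{equation}\label{large}
\sum_n|X_n|\ii{u<|X_n|\le1}\le2+W'+W''.
\end{equation}
The condition $\Lambda(u)\le1$ also gives
$\sum\E\zeta_n^2\ii{\zeta_n\le\sqrt u}\le u$ and $\E W''\le\sqrt u$. Thus
$\E W'\le2$ and $\Var W'\le u$, so that $\P(W'>3)\le u$.

The terms of $W''$ lie in $[0,1]$. So the sum of their products over ordered
pairs of distinct indices is at least $W''(W''-1)$. By pairwise independence, the
mean of this sum is at most $(\E W'')^2\le u$. Hence $\P(W''>2)\le u/2$.

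Finally, $\P(\max_n|X_n|>1)\le u$. Together with \eqref{central} and
\eqref{large}, these bounds give $\P(\max_k|S_k|>16)\le12u$.

\textbf{(II)} Let $u$ be inadmissible. At least one of the following four cases
occurs.

\emph{Case 1: $\sum\P(\xi_n>1)>u$.} The independent realization shows that
$T(\frac12)\ge1-e^{-u}\ge u/2$.

\emph{Case 2: $\Lambda(u)>1$.} Put
\[
\rho_n(x):=u^{-1}\min\big((x-z_n)_+,\sqrt u\,\big)\ii{x\le1},
\]
where now $z_n$ is the least nonnegative number for which
$\E\rho_n(\xi_n)\le1$. By continuity, $z_n=0$ or $\E\rho_n(\xi_n)=1$. In either
case
\[
\E\xi_n\rho_n(\xi_n)=z_n+u^{-1}\E\psi_{\sqrt u}(\bar\xi_n-z_n).
\]
The sum of these quantities is at least $\Lambda(u)>1$, so Lemma~\ref{lem:push}
applies with $\kappa=1$.

\emph{Case 3: $\theta_N>\kappa_0$.} Lemma~\ref{lem:push} applies with
$\rho_n(x):=(x/u)\ii{x\le u}$ and $\kappa=\kappa_0$.

\emph{Case 4: $\theta_N\le\kappa_0$ and $\Theta>1$.} Take the realization from
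Lemma~\ref{lem:multi}, and let $W:=|Y_1+\dots+Y_\tau|$. By
Lemma~\ref{lem:chain},
\[
\E(W^2\mid F)^{1/2}\le8+\sqrt{108}\,\Theta\le19\Theta.
\]
The Paley--Zygmund inequality gives
$\P(W>1/3400\mid F)\ge c_1:=\frac14(1700\cdot19)^{-2}$. By symmetry of the
$\mu_n$'s, the r.v.'s $X_n^*:=2Y_n-X_n$ also form a realization. Since
$Y_n=(X_n+X_n^*)/2$, we obtain $2T(1/3400)\ge c_1u/12$.

As $T$ is nonincreasing, (II) follows. It remains to prove the lemmas.

\begin{proof}[Proof of Lemma~\ref{lem:chain}]
Put $Y_n^l:=X_n\ii{|X_n|\le2^{-l}u}$. Let $I_l(k)$ be the member of $\D_l$
containing $k$, and let
\[
A_l(k):=\sum_{n\in I_l(k),\,n\le k}Y_n^l.
\]
Then $A_l(k)\to0$ as $l\to\infty$. Also, $A_0(k)=Y_1+\dots+Y_k$ a.s., because
$\theta_N\le1$ and $Y_n=0$ a.s.\ whenever $\theta_n=0$.

For $I\in\D_l$ let $R_I:=\sum_{n\in I}|Y_n^l-Y_n^{l+1}|$. By \eqref{wsmall},
$\E R_I\le2^{l+1}w_l(I)\le4\cdot2^{-l}$. By pairwise independence,
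$\Var R_I\le uw_l(I)$. Put
\[
Z_I:=|R_I-\E R_I|
+\sum_{J\in\D_{l+1},\,J\subseteq I}\Big|\sum_{n\in J}Y_n^{l+1}\Big|.
\]
There are at most four such $J$'s, and the $Y_n^{l+1}$'s are orthogonal. Hence
$\|Z_I\|_2\le3\sqrt{uw_l(I)}$. Moreover,
\[
|A_l(k)-A_{l+1}(k)|\le4\cdot2^{-l}+Z_{I_l(k)}.
\]
Summing over $l$, we get $\max_k|A_0(k)|\le8+Z$ with
$Z:=\max_k\sum_lZ_{I_l(k)}$.

Clearly $Z\in L^2$, and we may assume $\E Z^2>0$. Let $\tau$ be the first index
at which the maximum is attained, and put $m(I):=\E Z^2\ii{\tau\in I}/\E Z^2$.
By the Cauchy--Schwarz inequality,
\[
\E Z^2=\sum_l\sum_{I\in\D_l}\E ZZ_I\ii{\tau\in I}
\le3\sqrt u\,\|Z\|_2\sum_l\sum_{I\in\D_l}\sqrt{m(I)w_l(I)}.
\]
Thus $\|Z\|_2\le3\sqrt u\,\Theta$.
\end{proof}

For Lemmas~\ref{lem:push} and~\ref{lem:multi} we bias the summands on a rare
event and cancel the resulting dependence on its complement. The next two lemmas
provide the cancellation.

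\begin{lemma}\label{lem:neg}
Let $|f_n|\le\frac12$, $\int f_n\,d\mu_n=0$, and $\sum_n\int f_n^2\,d\mu_n\le1$.
Then there is a probability density with respect to
$\mu_1\otimes\dots\otimes\mu_N$ whose one-dimensional marginal densities equal
$1$ and whose two-dimensional marginal densities are
$1-\frac17f_n(x_n)f_k(x_k)$, $n\ne k$.
\end{lemma}

\begin{proof}
Regard $f_n$ as a function of the $n$th coordinate. Put
$\sigma_n^2:=\int f_n^2\,d\mu_n$ and $g_n:=f_n^2-\sigma_n^2$, so that
$|g_n|\le\frac14$. Define
\begin{align*}
D_1&:=3+\operatorname{Re}\prod_n(1-g_n+if_n),\qquad D_2:=\prod_n(1+g_n),\\
D_3&:=\Big(1+\sum_n\frac{g_n}{1-g_n}\Big)\prod_n(1-g_n).
\end{align*}
We have
\[
|1-g_n+if_n|^2=(1+\sigma_n^2)^2-f_n^2(1+2\sigma_n^2-f_n^2)\le(1+\sigma_n^2)^2,
\]
and so $D_1\ge3-e>0$. Clearly $D_2\ge0$. Also $D_3\ge0$, because
$g_n/(1-g_n)\ge-\sigma_n^2$.

Integrating out all coordinates except the $n$th and the $k$th turns $D_1$,
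$D_2$, $D_3$ into
\[
3+(1-g_n)(1-g_k)-f_nf_k,\qquad(1+g_n)(1+g_k),\qquad1-g_ng_k,
\]
respectively. So $(D_1+D_2+2D_3)/7$ is as required. (For $N=1$ it equals $1$.)
\end{proof}

\begin{lemma}\label{lem:signs}
Let $m$ be a probability measure on $[N]$. Let $\beta_n\colon[N]\to[-1,1]$
satisfy $\int(\sum_nx_n\beta_n)^2\,dm\le u^{-1}\sum_nx_n^2$ for all $x\in\R^N$.
Then there exist pairwise independent symmetric signs $\eps_n$, an event $F$ of
probability $u/6$, and a random index $\tau$ such that, given $F$, the
distribution of $\tau$ is $m$ and $\E(\eps_n\mid F,\tau)=\beta_n(\tau)$.
\end{lemma}

\begin{proof}
The matrix $G$ with entries $G_{nk}:=u\int\beta_n\beta_k\,dm$ is positive
semidefinite, and its operator norm is at most $1$. Let
$\lambda:=1/(3-u)\le\frac12$ and $\Sigma_{nk}:=\sin(\frac\pi2\lambda G_{nk})$.
The operator norm is submultiplicative under entrywise products, so
$\|\Sigma\|\le\sinh\frac\pi4<1$. The diagonal of $\Sigma$ is nonnegative. Hence
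the matrix with unit diagonal and off-diagonal entries $-\Sigma_{nk}$ is the
covariance matrix of a centered Gaussian vector. The signs of its coordinates
have correlations $\frac2\pi\arcsin(-\Sigma_{nk})=-\lambda G_{nk}$.

With probability $1-u/3$, let $(\eps_n)$ be these signs. With probability $u/3$,
draw $\tau$ from $m$ and an independent symmetric sign $\sigma$, and let the
$\eps_n$'s be conditionally independent with means $\sigma\beta_n(\tau)$. Then
$\E\eps_n=0$, and for $n\ne k$
\[
\E\eps_n\eps_k=-(1-u/3)\lambda G_{nk}+G_{nk}/3=0.
\]
For signs, this means pairwise independence. Let $F$ be the event that the
second alternative occurs and $\sigma=1$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:push}]
Multiplying all $\rho_n$ by a common factor in $(0,1]$, we may assume
$\sum\E\xi_n\rho_n(\xi_n)=\kappa$. Put
\[
r_n:=\E\rho_n(\xi_n),\qquad
f_n(x):=\frac{2\rho_n(x_+)-r_n}{4s}\quad(x\in\R).
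\]
Since $\mu_n$ is symmetric and $\rho_n(0)=0$, we have $\int f_n\,d\mu_n=0$.
Further, $|f_n|\le\frac12$ and
\[
\sum_n\int f_n^2\,d\mu_n\le\frac u8\sum_n\E\rho_n(\xi_n)^2\le\frac\kappa8.
\]
Mix the probability densities $\prod(1+4sf_n)$ and $\prod(1-f_n)$ and the density
from Lemma~\ref{lem:neg}, with weights proportional to
\[
1,\qquad4s,\qquad7(16s^2+4s).
\]
In each two-dimensional marginal the terms $f_n$, $f_k$, and $f_nf_k$ cancel. So
the mixture is the distribution of a realization. The first component has weight
$(1+32s+112s^2)^{-1}\ge u/145$.

Under the first component the $X_n$'s are independent, with distributions
\[
2\rho_n(x_+)\,\mu_n(dx)+(1-r_n)\,\mu_n(dx).
\]
Let $W$ be the sum of those $X_n$'s that are drawn from the first term, which has
mass $r_n$. Then $W$ is a sum of independent r.v.'s with values in $[0,1]$, and
$\E W=\kappa$. So $\E W^2\le\kappa^2+\kappa\le2\kappa$, and the Paley--Zygmund
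inequality gives $\P(W\ge\kappa/2)\ge\kappa/8$. Given which summands enter $W$
and their values, $S_N-W$ is symmetric. Thus, under the first component,
$S_N\ge\kappa/2$ with probability at least $\kappa/16$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:multi}]
Fix an even integer $L_0\ge8$ so large that, with
$\mathcal L:=\{L_0,2L_0,4L_0,\dots\}$,
\[
\sum_{L\in\mathcal L}8L^22^{-L/4}\le\tfrac1{24}.
\]
Put $\kappa_0:=(24L_0)^{-2}$. Let $m$ be a maximizer in \eqref{Theta}.

\emph{Step 1: groups of comparable intervals.} Put
$H_l:=\sum_{I\in\D_l}\sqrt{m(I)w_l(I)}$. By the Cauchy--Schwarz inequality, such
a sum does not decrease when the partition is made coarser. So $H_l$ is
nonincreasing, $H_0\le\sqrt{\kappa_0}$, and
\[
H_{6L}\le H_L^*:=\sum_{J\in\D_L}\sqrt{m(J)w(J)},
\qquad\text{where }w(J):=w_{6L}(J)\text{ for }J\in\D_L.
\]
From now on, each interval is considered together with its level $L$. Grouping
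the terms of $\Theta=\sum H_l$ over the ranges $6L\le l<12L$, we get
\begin{equation}\label{H}
\Theta\le\tfrac14+6\sum_{L\in\mathcal L}LH_L^*.
\end{equation}

Fix $L\in\mathcal L$. At most $4^L$ intervals $J\in\D_L$ have $w(J)>0$. Discard
the intervals with $m(J)<2^{-3L}$ or $w(J)<2^{-3L}$. By the Cauchy--Schwarz
inequality, they contribute at most $2\cdot2^{-L/2}$ to $H_L^*$.

Put two of the remaining intervals into the same group $\Gamma$ if they lie in
the same member of $\D_{L/2}$ and have the same values of
\[
m_\Gamma:=2^{\lfloor\log_2m(J)\rfloor}\quad\text{and}\quad
w_\Gamma:=2^{\lfloor\log_2w(J)\rfloor}.
\]
Note that $m_\Gamma,w_\Gamma\ge2^{-3L}$. There are at most $2^L(3L+1)^2$ groups.
Discard the groups with fewer than $2^{L/2}$ members. By \eqref{wsmall}, their
total $w$-mass is at most $2(3L+1)^22^{-L/2}$, so they contribute at most
$\sqrt2\,(3L+1)2^{-L/4}$ to $H_L^*$.

The total loss at level $L$ is thus at most $8L2^{-L/4}$. On a retained group,
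$\sqrt{m(J)w(J)}\le2\sqrt{m_\Gamma w_\Gamma}$. Denote the size and the level of
$\Gamma$ by $g_\Gamma$ and $L_\Gamma$. Since $\Theta>1$, \eqref{H} gives
\begin{equation}\label{groups}
\sum_\Gamma L_\Gamma\,g_\Gamma\sqrt{m_\Gamma w_\Gamma}
\ge\frac12\Big(\frac{\Theta-1/4}6-\frac1{24}\Big)\ge\frac\Theta{24}.
\end{equation}
The sum is over the retained groups of all levels. There are finitely many of
them, because $2^{L_\Gamma/2}\le g_\Gamma\le N$.

\emph{Step 2: the absolute values.} Take $\xi_1,\dots,\xi_N$ independent. For
$J$ in a retained group of level $L$ put
\[
\xi_n^L:=\xi_n\ii{\xi_n\le2^{-6L}u},\qquad
\hat w(J):=u^{-1}\sum_{n\in J}(\xi_n^L)^2.
\]
Then $\E\hat w(J)=w(J)$ and $\Var\hat w(J)\le2^{-12L}w(J)$. By Chebyshev's
inequality, $\P(\hat w(J)<w(J)/2)\le4\cdot2^{-9L}$. So the event $\Omega_0$ that
$\hat w(J)\ge w(J)/2$ for all retained $J$ has probability at least
$1-4\sum_{L\in\mathcal L}2^{-7L}\ge\frac12$. In Step~3, fix a point of
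$\Omega_0$.

\emph{Step 3: the biases.} Let $\Gamma$ be a retained group of level $L$, with
members $J_1,\dots,J_g$ listed from left to right. Define the $g\times g$ matrix
$M=M^\Gamma$ by
\[
M_{ii}:=0,\qquad M_{ij}:=\frac1g\cot\frac{\pi(i-j)}g\quad(i\ne j).
\]
It is an antisymmetric circulant matrix, and its row and column sums vanish. The
classical identity
\[
\sum_{d=1}^{g-1}\cot\frac{\pi d}g\,\sin\frac{2\pi dr}g=g-2r
\qquad(1\le r\le g-1)
\]
shows that its eigenvalues have moduli at most $1$. So $\|M\|\le1$. Since
$\cot(\pi d/g)\ge g/(4d)$ for $d\le g/4$, while $g\ge2^{L/2}$ and $L\ge8$,
\begin{equation}\label{cot}
\sum_{j<i}M_{ij}=\sum_{1\le d<g/2}\Big(1-\frac{2d}g\Big)\cot\frac{\pi d}g
\ge\frac g8\ln\frac g4\ge\frac{gL}{48}.
\end{equation}

For $J\in\Gamma$ define $p_J\in L^2(m)$ and $q_J\in\R^N$ by
\[
p_J(k):=\frac{\ii{k\in J}}{m(J)},\qquad
q_J(n):=\frac{\xi_n^L\ii{n\in J}}{u\,\hat w(J)}.
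\]
Put
\[
\beta_n^\Gamma(k):=\sqrt{m_\Gamma w_\Gamma/2}\,
\sum_{i,j}M_{ij}\,p_{J_i}(k)\,q_{J_j}(n),\qquad
\beta_n:=\sum_\Gamma\beta_n^\Gamma.
\]
We check the two hypotheses of Lemma~\ref{lem:signs}.

First,
$|\beta_n^\Gamma(k)|\le\sqrt2\,2^{-6L}/\sqrt{m_\Gamma w_\Gamma}
\le\sqrt2\,2^{-3L}$.
For given $n$ and $k$, at most one group of each level contributes. So
$|\beta_n|\le1$.

Second, consider the operator $A_\Gamma\colon\R^N\to L^2(m)$ given by
$A_\Gamma x:=\sum_nx_n\beta_n^\Gamma$. Within $\Gamma$, the $p_J$'s are
orthogonal with squared norms at most $1/m_\Gamma$. The $q_J$'s are orthogonal
with squared norms at most $2/(uw_\Gamma)$. Hence $\|A_\Gamma\|\le u^{-1/2}$.

We claim that the ranges of the operators $A_\Gamma$ are mutually orthogonal,
and that so are the ranges of their adjoints. For two groups of the same level
the supports are disjoint. Now let $J'$ belong to a group of level $L'<L$, so
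that $L'\le L/2$. The intervals of $\Gamma$ lie in a single member of
$\D_{L/2}$. So they are either all disjoint from $J'$ or all contained in $J'$.
In the latter case, since $\xi_n^{L'}\xi_n^L=(\xi_n^L)^2$,
\[
\langle p_{J'},p_J\rangle_{L^2(m)}=\frac1{m(J')},\qquad
\langle q_{J'},q_J\rangle=\frac1{u\,\hat w(J')}\qquad(J\in\Gamma).
\]
In both cases these inner products do not depend on $J\in\Gamma$. The row and
column sums of $M$ vanish, so $p_{J'}$ is orthogonal to the range of $A_\Gamma$,
and $q_{J'}$ to the range of $A_\Gamma^*$. This proves the claim. Therefore
$\|\sum_\Gamma A_\Gamma\|\le u^{-1/2}$, which is the second hypothesis.

Finally, $\sum_n\xi_nq_J(n)=1$, $\int p_J\,dm=1$, and $M_{ii}=0$. So, by
\eqref{groups} and \eqref{cot},
\begin{equation}\label{gain}
\sum_km(\{k\})\sum_{n\le k}\xi_n\beta_n(k)
=\sum_\Gamma\sqrt{m_\Gamma w_\Gamma/2}\,\sum_{j<i}M_{ij}^\Gamma
\ge\frac{\Theta}{24\cdot48\sqrt2}\ge\frac\Theta{1700}.
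\end{equation}

\emph{Step 4: the signs.} Given $(\xi_n)$, on $\Omega_0$ take $(\eps_n)$, $F$,
and $\tau$ from Lemma~\ref{lem:signs}. Their conditional distribution depends
measurably on $(\xi_n)$. Off $\Omega_0$, take independent symmetric signs, and
let $F$ not occur.

For every value of $(\xi_n)$ the signs are symmetric and pairwise independent.
So $\xi_n,\xi_k,\eps_n,\eps_k$ are independent for $n\ne k$, and the r.v.'s
$X_n:=\eps_n\xi_n$ form a realization. Also, $\P(F)=\P(\Omega_0)\,u/6\ge u/12$.
Since $\beta_n=0$ whenever $\xi_n>u$, the conditional mean of $Y_1+\dots+Y_\tau$
given $F$ and $(\xi_n)$ is the left-hand side of \eqref{gain}.
\end{proof}

This completes the proof of Theorem~\ref{th:max}, and with it that of
Theorem~\ref{th:slln}.

\end{document}
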